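\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title[Comparison and uniqueness in law]{Viscosity comparison and uniqueness in law without ellipticity or bracket conditions: the sharp H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study diffusions with generator $\sum\gamma_{ij}V_iV_j+b\cdot D$, where the vector fields $V_i$ and $b$ may degenerate in an arbitrary way and the matrix $\gamma$ is positive definite but only $\theta$-H\"older. If $b$ is of class $C^k$ and the $V_i$ are of class $C^{k+1}$, then uniqueness in law and viscosity comparison hold for $\theta>1/(k+1)$. Both can fail for every $\theta<1/(k+1)$. For smooth fields any H\"older exponent is enough, while a modulus weaker than all powers is not. We also show that comparison is equivalent to uniqueness in law for all bounded continuous coefficients, and we extend the case $k=1$ to Isaacs equations with controlled volatility.
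\end{abstract}

\maketitle

\section{Introduction}
Bayraktar and S\^{\i}rbu \cite{BS} showed how to verify a non-smooth solution of a linear parabolic equation. For a stochastic differential equation with continuous coefficients, they constructed a viscosity supersolution and a viscosity subsolution which enclose the expected pay-off of every weak solution. Under a comparison principle the two coincide, and the resulting function is a martingale along the diffusion. The scheme was later carried out for control problems \cite{BS2} and games \cite{Sirbu}, and the passage from comparison to uniqueness in law was made abstract in \cite{CK}. All of this rests on one hypothesis. For which coefficients does comparison hold?

There are two classical regimes. If the coefficients are Lipschitz, the noise may degenerate arbitrarily \cite{Ishii,CIL}. If the noise is non-degenerate, continuity is enough for uniqueness in law \cite{SV}. The natural common ground is the class of operators
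\begin{equation}\label{operator}
L=\sum_{i,j=1}^m\gamma_{ij}V_iV_j+b\cdot D,
\end{equation}
where the regular vector fields $V_i$ and $b$ carry the degeneracy and the positive definite matrix $\gamma$ carries the roughness. It contains every system
\begin{equation}\label{twoblock}
dX_t=\Sigma(t,X_t,Y_t)\,dW_t,\qquad dY_t=\beta(t,X_t,Y_t)\,dt
\end{equation}
with $\Sigma$ non-degenerate, such as a local volatility model that depends on running averages.

The theory of \eqref{operator} has been developed under H\"ormander's bracket condition. See \cite{BBLU,BZ} for heat kernels and a priori estimates, and \cite{Priola,Menozzi,CM} for uniqueness in law for chains of type \eqref{twoblock} under a rank condition on $\beta$. Without such a condition, the closest results known to us concern exponents near $1/2$ or above. Kulik and Scheutzow \cite{KS} prove uniqueness in law for non-degenerate delay equations whose volatility is H\"older of order greater than $1/2$. Ishii and Lions \cite{IL} prove comparison for uniformly elliptic Isaacs equations in the same range, and slightly smaller exponents, depending on the ellipticity, are allowed in \cite{Krylov14}.

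Here we remove the bracket condition and find the price of doing so. For $b\in C^k$ and $V_i\in C^{k+1}$, the critical H\"older exponent of $\gamma$ is $1/(k+1)$. Above it, uniqueness in law and comparison hold (Theorem \ref{main}). Below it, both fail already for \eqref{twoblock} in the plane (Theorem \ref{counter}). In particular, the theorem of Stroock and Varadhan survives an arbitrary smooth degeneracy if $\gamma$ is H\"older, but not if it is merely continuous. We also prove the converse of the result of \cite{BS}, namely that uniqueness in law implies comparison (Proposition \ref{equivalence}). Finally, for $k=1$ we obtain comparison for Isaacs equations at the optimal exponent (Theorem \ref{isaacs}).

The exponent arises as follows. Add an independent noise of size $r^{k+1}$. This moves the path by $r^{k+1}$, and so changes $\gamma$ along it by $r^{(k+1)\theta}$. At scales slightly below $r$, the new noise hides the roughness of the fields and all their long brackets. We can then lift the equation to a nilpotent group, following Rothschild and Stein \cite{RS}. The second derivatives of a solution along the fields turn out to be at most about $r^{-2}$. The main point is that \emph{on average along the path} they are only about $r^{-1}$. The total error is therefore about $r^{(k+1)\theta-1}$.

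\section{The set-up and main results}
We write $z=(t,x)\in\R^{1+d}$, and use $D$ for derivatives in $x$ and $\nabla$ for derivatives in $z$. The space $C^k_b$ consists of the functions whose derivatives in $z$ up to order $k$ are continuous and bounded. We denote by $\|\cdot\|$ the supremum norm and by $[\,\cdot\,]_\theta$ the H\"older seminorm. Repeated indices $i,j\geq1$ are summed.

Let $\mu$ and $\Sigma$ be bounded and continuous on $\R^{1+d}$. Then
\begin{equation}\label{sde}
dX_t=\mu(t,X_t)\,dt+\Sigma(t,X_t)\,dW_t,\qquad X_s=x,
\end{equation}
has weak solutions. For $T>0$ and $g$ bounded and continuous, let $v_*(s,x)$ and $v^*(s,x)$ be the infimum and the supremum of $\E[g(X_T)]$ over all of them. With $L=\mu\cdot D+\frac12\operatorname{tr}(\Sigma\Sigma^TD^2)$, the associated equation is
\begin{equation}\label{pde}
-u_t-Lu=0\ \text{ on }(0,T)\times\R^d,\qquad u(T,\cdot)=g.
\end{equation}
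Subsolutions are bounded, upper semicontinuous on $(0,T]\times\R^d$, and at most $g$ at time $T$. Supersolutions are defined symmetrically. Both are understood in the viscosity sense.

\begin{Definition}
Condition $CP(T,g)$ holds if $u\le v$ on $(0,T]\times\R^d$ for every subsolution $u$ and every supersolution $v$ of \eqref{pde}.
\end{Definition}

By \cite[Theorems 2.1 and 2.2]{BS}, there are a supersolution $v^-$ and a subsolution $v^+$ with $v^-\le v_*\le v^*\le v^+$. Under $CP(T,g)$ these four functions coincide with the unique bounded continuous viscosity solution, which is a martingale along every weak solution of \eqref{sde}.

\subsection{Comparison from uniqueness in law}
We first show that the hypothesis of \cite{BS} is necessary as well as sufficient.

\begin{Proposition}\label{equivalence}
Every subsolution of \eqref{pde} is at most $v^*$, and every supersolution is at least $v_*$. Hence $v^+=v^*$ and $v^-=v_*$, and $CP(T,g)$ holds if and only if $v_*=v^*$ on $(0,T]\times\R^d$.
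\end{Proposition}

\begin{Remark}
The proof is a variant of Krylov's shaking of the coefficients \cite{Krylov00}. Related descriptions of value functions as extremal solutions appear in \cite{FV} and, for uniformly elliptic equations with measurable coefficients, in \cite{CPP}.
\end{Remark}

\begin{proof}
Choose uniformly bounded functions $\mu_n,\Sigma_n,\rho_n,g_n$, each of them Lipschitz, such that
\[
|\mu-\mu_n|+|\Sigma-\Sigma_n|\le\rho_n,\qquad g_n\ge g,
\]
and such that $\rho_n\to0$ and $g_n\to g$ locally uniformly. Consider the problem of maximizing $\E[g_n(X_T)]$ with drift $\mu_n+\rho_ne$ and volatility $\Sigma_n+\rho_ne'$, over controls $|e|,|e'|\le1$. Its coefficients are Lipschitz, so its value function dominates every subsolution of its Bellman equation \cite[Chapter 4]{Pham}. A subsolution $u$ of \eqref{pde} is such a subsolution, since at each point some control reproduces $(\mu,\Sigma)$. Thus there are controlled processes $X^n$ starting from $(s,x)$ with
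\[
u(s,x)\le\E[g_n(X^n_T)]+1/n .
\]
Their laws are tight. Since $\rho_n\to0$ locally uniformly, any limit solves the martingale problem for $L$, and so is the law of a weak solution of \eqref{sde}. Therefore $u\le v^*$. Supersolutions are treated by changing signs, and the rest follows from $v^-\le v_*\le v^*\le v^+$.
\end{proof}

\subsection{Uniqueness above the critical exponent}
Let $\sigma$ be a $d\times m$ matrix function with columns $\sigma_i$. Set $V_i=\sigma_i\cdot D$ and $\Gamma_{ij}=(D\sigma_j)\sigma_i$. Let $\gamma$ be a symmetric $m\times m$ matrix function with
\begin{equation}\label{ell}
\lambda I\le\gamma\le\lambda^{-1}I
\end{equation}
for some $\lambda\in(0,1]$. The operator \eqref{operator} is the generator of \eqref{sde} for
\begin{equation}\label{coeff}
\mu=b+\gamma_{ij}\Gamma_{ij},\qquad \Sigma=\sqrt2\,\sigma\gamma^{1/2}.
\end{equation}
No condition is placed on the rank of $\sigma$ or on any bracket. Our main result is the following.

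\begin{Theorem}\label{main}
Let $k\ge1$ be an integer. Assume \eqref{ell}, $\sigma\in C_b^{k+1}$, $b\in C_b^k$, and
\[
[\gamma]_\theta<\infty\quad\text{for some }\ \frac1{k+1}<\theta\le1 .
\]
Then \eqref{sde}, \eqref{coeff} has a unique weak solution in law for every $(s,x)$, and $CP(T,g)$ holds for every $T$ and every bounded continuous $g$. In particular, \eqref{pde} has a unique bounded continuous viscosity solution, which equals the expected pay-off and is a martingale along the diffusion.
\end{Theorem}

\begin{Remark}
The term $\gamma_{ij}\Gamma_{ij}$, which makes the class invariant under changes of coordinates, cannot be dropped. For $dX=\sqrt{2\gamma}\,dW$ and $dY=X\,dX$, the process $Q=X^2-2Y-2t$ satisfies $dQ=2(\gamma-1)\,dt$. The choice $\gamma=1+\min(|Q|^\theta,1)$ then gives Peano's non-uniqueness for any $\theta<1$.
\end{Remark}

The proof uses an estimate that bounds the derivatives of a solution at a point by its oscillation along a single random path.

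\begin{Definition}\label{along}
Let $V_0,\dots,V_n$ be smooth vector fields. A continuous process $Z$ \emph{moves along} them with bounds $(\lambda,\Lambda)$ if, for every smooth $F$,
\begin{multline*}
dF(Z_t)=\big(V_0F+(A_tA_t^T)_{ij}V_iV_jF+\beta_{t,i}V_iF\big)(Z_t)\,dt\\
+\sqrt2\,V_iF(Z_t)\,(A_t\,dW_t)_i .
\end{multline*}
Here $W$ is an $n$-dimensional Brownian motion, and $A$, $\beta$ are progressively measurable with $\lambda I\le A_tA_t^T\le\lambda^{-1}I$ and $|\beta_t|\le\Lambda$.
\end{Definition}

\begin{Proposition}\label{key}
Fix $\theta,\eta\in(0,1)$, $K>0$ and constants $C_0,C_1,\dots$. Let $r\in(0,1)$, and assume the following.
\begin{enumerate}
\item The vector fields $V_0,\dots,V_n$ on $\R^{1+d}$ satisfy $\|\nabla^lV_i\|\le C_lr^{-l}$ for all $l\ge0$.
\item The smooth function $u$ satisfies $\|\nabla u\|_{C^2}\le C_0r^{-K}$ and
\[
V_0u+a_{ij}V_iV_ju+\beta_iV_iu=f,
\]
where the symmetric matrix $a$ satisfies \eqref{ell}, $[a]_\theta+\|f\|_{C^1}\le C_0$, and $\|\beta\|+r^\theta[\beta]_\theta\le C_0/r$.
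\item The process $Z$ starts at a point $z$ and moves along the fields with bounds $(\lambda,C_0/r)$.
\end{enumerate}
Set $\psi=\sum_{i,j\ge1}|V_iV_ju|+r^{-1}\sum_{i\ge1}|V_iu|$. If $r\le r_0$, then
\begin{equation}\label{keybound}
\psi(z)\le Cr^{-2-4\eta}\Big(r^2+\E\sup_{0\le t\le r^2}|u(Z_t)-u(z)|\Big).
\end{equation}
The constants $r_0>0$ and $C$ depend only on $n,d,\lambda,\theta,\eta,K$ and the $C_l$.
\end{Proposition}

The process need not be Markov, and its coefficients need not be those of the equation. Proposition \ref{key} is proved in the Appendix.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\theta<1$. Choose $\eta\in(0,1)$ with
\begin{equation}\label{eta}
5\eta<(k+1)\theta-1 .
\end{equation}
Fix $s<T$ and $f\in C_c^\infty((-\infty,T)\times\R^d)$. We show that $\E\int_s^Tf(t,X_t)\,dt$ is the same for all weak solutions starting from $(s,x)$. Below, $r>0$ is small and constants do not depend on it.

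\smallskip\noindent{\bf Step 1.} \emph{A regularized equation.}
Let $\sigma^r$ and $b^r$ be the convolutions of $\sigma$ and $b$ at scale $r$ with a smooth compactly supported kernel of integral one whose moments of orders $1,\dots,k$ vanish. Then
\[
\|\nabla^l(\sigma-\sigma^r)\|\le Cr^{k+1-l}\quad(l\le2),\qquad
\|\nabla^l(b-b^r)\|\le Cr^{k-l}\quad(l\le1).
\]
Define $\Gamma^r$ from $\sigma^r$, and for an $m\times m$ matrix $q$ put
\[
c(z,q)=(b-b^r)(z)+q_{ij}(\Gamma_{ij}-\Gamma^r_{ij})(z).
\]
For bounded $q$, this function of $z$ is bounded by $Cr^k$ and has Lipschitz constant at most $Cr^{k-1}$. Let $\bar\gamma$ and $\bar c$ be the convolutions of $\gamma$ and of $c(\cdot,\gamma(\cdot))$ with a non-negative smooth kernel at scale $h=r^{k+2}$. Then $\bar\gamma$ satisfies \eqref{ell}, $[\bar\gamma]_\theta\le C$, and
\begin{equation}\label{cbounds}
\|\bar c\|+r^\theta[\bar c]_\theta\le Cr^k,\qquad
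\|\bar\gamma-\gamma\|+r^{-k}\|\bar c-c(\cdot,\gamma)\|\le Cr^{(k+1)\theta}.
\end{equation}
With $n=m+d$, define
\[
V_0^r=\partial_t+b^r\cdot D,\qquad V^r_i=\sigma_i^r\cdot D\ \ (1\le i\le m),\qquad V^r_{m+l}=r^{k+1}\partial_{x_l}\ \ (1\le l\le d).
\]
Let $u=u_r$ be the bounded solution of
\begin{equation}\label{reg}
V_0^ru+\sum_{i,j=1}^m\bar\gamma_{ij}V^r_iV^r_ju+r^{2k+2}\Delta u+\bar c\cdot Du=f
\end{equation}
that vanishes at all times later than the support of $f$. The equation is uniformly parabolic with smooth coefficients, so $u$ is smooth on $\R^{1+d}$. By the maximum principle, $\|u\|\le C$.

We need a crude bound on its derivatives. The second order coefficient $\mathsf a$ of \eqref{reg} satisfies $h^2I\le\mathsf a\le CI$, and the derivatives of order $l$ of all coefficients are $O(h^{-l})$. Near any point $(t_0,x_0)$, substitute
\[
t=t_0+h^8t',\qquad x=x_0+h^4\mathsf a(t_0,x_0)^{1/2}x' .
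\]
On the unit cylinder the new coefficients are within $O(h)$, in each $C^l$, of those of the backward heat equation. The classical interior estimates give
\begin{equation}\label{crude}
\|u\|_{C^3}\le Ch^{-24}=Cr^{-K},\qquad K=24(k+2).
\end{equation}
Conditions (1) and (2) of Proposition \ref{key} therefore hold, with $a=\operatorname{diag}(\bar\gamma,I)$ and $\beta=(0,r^{-k-1}\bar c)$. Define $\psi$ as there, so that $\psi\le Cr^{-K-1}$.

\smallskip\noindent{\bf Step 2.} \emph{A process that follows the given solution.}
Let $(X,W)$ be any weak solution, and set $\gamma_t=\gamma(t,X_t)$. Take an independent $d$-dimensional Brownian motion $\widetilde W$. We work on the path space of $(X,W,\widetilde W)$, so that regular conditional probabilities exist. Let $X'$ solve
\[
dX'_t=(b+\gamma_{t,ij}\Gamma_{ij})(t,X'_t)\,dt+\sqrt2\,\sigma^r(t,X'_t)\gamma_t^{1/2}dW_t+\sqrt2\,r^{k+1}d\widetilde W_t
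\]
with $X'_s=x$. The coefficients are random but Lipschitz in $X'$, and $X$ solves the same equation up to terms of size $r^{k+1}$ in the volatility. Gronwall's lemma gives
\begin{equation}\label{close}
\E\sup_{s\le t\le T}|X_t-X'_t|^p\le C_p\,r^{(k+1)p},\qquad p\ge2 .
\end{equation}
The drift of $X'$ equals $b^r+\gamma_{t,ij}\Gamma^r_{ij}+c(\cdot,\gamma_t)$. Hence $Z_t=(t,X'_t)$ moves along $V_0^r,\dots,V_n^r$ with bounds $(\lambda,C/r)$, where
\[
A_t=\operatorname{diag}(\gamma_t^{1/2},I),\qquad \beta_t=\big(0,\,r^{-k-1}c(Z_t,\gamma_t)\big).
\]
By It\^o's formula and \eqref{reg},
\begin{equation}\label{ito}
du(Z_t)=\big(f(Z_t)+R_t\big)\,dt+dM_t ,
\end{equation}
where $M$ is a square integrable martingale with $M_s=0$. Since $r^k|Du|\le\psi$, \eqref{cbounds} gives
\[
|R_t|\le C\big(|\gamma_t-\gamma(Z_t)|+r^{(k+1)\theta}\big)\psi(Z_t).
\]

\smallskip\noindent{\bf Step 3.} \emph{The error tends to zero.}
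Consider the finite quantities
\[
I=\E\int_s^T\psi(Z_t)\,dt,\qquad J=\E\int_s^T|R_t|\,dt .
\]
By \eqref{close}, the probability that $\sup|X-X'|>r^{k+1-\eta}$ is smaller than any power of $r$. On that event we use $\psi\le Cr^{-K-1}$, and off it we use the H\"older continuity of $\gamma$. This yields
\begin{equation}\label{JI}
J\le Cr^{(k+1)\theta-\eta}I+Cr .
\end{equation}
Since $u$ is bounded, It\^o's formula for $u(Z_t)^2$ gives $\E\langle M\rangle_T\le C(1+J)$. By \eqref{ito}, Doob's inequality, the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
\int_s^{T-r^2}\E\sup_{t\le t'\le t+r^2}|u(Z_{t'})-u(Z_t)|\,dt
&\le r^2(C+J)+C\big(r^2\,\E\langle M\rangle_T\big)^{1/2}\\
&\le Cr(1+J).
\end{align*}
Apply Proposition \ref{key} under the conditional law given the past at time $t$, and integrate in $t$. As $\psi=0$ after time $T-r^2$, we obtain
\[
I\le Cr^{-1-4\eta}(1+J).
\]
Together with \eqref{JI}, this gives $J\le Cr^{(k+1)\theta-1-5\eta}(1+J)+Cr$. By \eqref{eta}, $J\to0$ as $r\to0$.

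Taking expectations in \eqref{ito} and using \eqref{close}, we conclude that
\[
\E\int_s^Tf(t,X_t)\,dt=-\lim_{r\to0}u_r(s,x).
\]
The right side does not depend on the weak solution. By continuity of paths, the law of $X_t$ is uniquely determined for all $s\le t\le T$ and all $x$. This implies uniqueness in law \cite[Theorem 6.2.3]{SV}. Proposition \ref{equivalence} gives $CP(T,g)$, and the last assertion follows from \cite{BS}.
\end{proof}

\subsection{Non-uniqueness below the critical exponent}
Take $d=2$, $m=1$ and $V_1=\partial_x$, with coordinates $(x,y)$. With a slight abuse of notation, consider
\begin{equation}\label{plane}
dX_t=\sqrt{2\gamma(t,X_t,Y_t)}\,dW_t,\qquad dY_t=b(t,X_t)\,dt,\qquad \tfrac12\le\gamma\le\tfrac32 .
\end{equation}

\begin{Theorem}\label{counter}
In each of the following cases there is a system \eqref{plane} for which uniqueness in law fails, and $CP(T,g)$ fails for some $T$ and some smooth bounded $g$.
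\begin{enumerate}
\item $b\in C_b^k$ and $[\gamma]_\theta<\infty$, for any given $k\ge1$ and $0<\theta<1/(k+1)$.
\item $b\in C_b^\infty$ and $\gamma$ has modulus of continuity $C\omega$, for any given concave modulus $\omega$ such that $\omega(\rho)/\rho^\theta\to\infty$ as $\rho\to0$ for every $\theta>0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The second case includes $\omega(\rho)=\exp(-\sqrt{\log(1/\rho)})$ for small $\rho$. So Dini continuity is not enough, even for smooth fields.
\end{Remark}

\begin{proof}
In the first case put $\omega(\rho)=\rho^\theta$. The idea comes from periodic homogenization. A small oscillation of $\gamma$ biases the time that $X$ spends in each part of a period of $b$, and this creates a drift for $Y$ away from zero.

\smallskip\noindent{\bf Step 1.} \emph{The coefficients.}
For $n\ge n_0$, with $n_0$ large, set
\[
\ell_n=2^{-n},\quad \tau_n=n^{-2},\quad A_n=\omega(\ell_n),\quad
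\varepsilon_n=\frac{A_n\tau_n}{128},\quad B_n=\frac{\ell_n}{8\varepsilon_n}.
\]
Let $t_n=1+\sum_{j\ge n}\tau_j$ and $T=t_{n_0}$. Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\int\chi^2\ge1/2$, and put $\chi_n(t)=\chi((t-t_{n+1})/\tau_n)$. Fix a smooth $\zeta:\R\to[-1,1]$ with $\zeta(y)=\operatorname{sgn}y$ for $|y|\ge1/2$. Define
\[
b=\sum_nB_n\chi_n(t)\cos\frac x{\varepsilon_n},\qquad
\gamma=1-\sum_nA_n\chi_n(t)\,\zeta\Big(\frac y{\ell_n}\Big)\cos\frac x{\varepsilon_n}.
\]
The terms have disjoint supports in time. The derivatives of order at most $k$ of the $n$th term of $b$ are $O(\ell_n\varepsilon_n^{-k-1})$. This tends to zero for the given $k$ in case (1), and for every $k$ in case (2). So $b$ has the stated regularity, and $\ell_n\le\varepsilon_n\le\tau_n$ for large $n$. The $n$th term of $\gamma$ is bounded by $\omega(\ell_n)\le1/2$ and has Lipschitz constant at most $C\omega(\ell_n)/\ell_n$. By concavity, $\gamma$ has modulus $C\omega$.

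\smallskip\noindent{\bf Step 2.} \emph{One time interval doubles $Y$.}
Fix a sign $\varsigma=\pm1$, and suppose that $\varsigma Y\ge\ell_n$ at time $t_{n+1}$. Condition on the past and drop the index $n$ from $A,B,\chi,\varepsilon,\ell,\tau$. Up to time $t_n$, and as long as $\varsigma Y\ge\ell/2$, consider
\[
Q=\varsigma Y+B\varepsilon^2\Big(\varsigma\chi\cos\frac X\varepsilon+\frac A8\chi^2\cos\frac{2X}\varepsilon\Big).
\]
In this region $1-\gamma=\varsigma A\chi\cos(X/\varepsilon)$. Apart from the terms containing $\chi'$, the drift of $Q$ is therefore
\[
AB\chi^2\Big(\cos^2\frac X\varepsilon-\frac\gamma2\cos\frac{2X}\varepsilon\Big)
=\frac{AB\chi^2}2\Big(1+(1-\gamma)\cos\frac{2X}\varepsilon\Big)\ge\frac{AB\chi^2}4 .
\]
The integral of the terms containing $\chi'$ is $O(B\varepsilon^2)$, and so is $Q-\varsigma Y$. The martingale part of $Q$ has quadratic variation at most $CB^2\varepsilon^2\tau$, so it stays below $B\varepsilon$ in absolute value except with probability $C\tau$. Outside this exceptional event, for $n_0$ large,
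\[
\varsigma Y_t\ge\ell-2B\varepsilon+\frac{AB}4\int_{t_{n+1}}^t\chi^2
=\frac{3\ell}4+\frac{AB}4\int_{t_{n+1}}^t\chi^2 .
\]
Hence $\varsigma Y$ never reaches $\ell/2$, and $\varsigma Y_{t_n}\ge AB\tau/8=2\ell=\ell_{n-1}$.

\smallskip\noindent{\bf Step 3.} \emph{Two solutions.}
Take $n_0$ so large that $C\sum_{n\ge n_0}\tau_n\le1/4$. By Step 2, a weak solution starting from $(0,\varsigma\ell_n)$ at time $t_{n+1}$ satisfies $\varsigma Y_T\ge\ell_{n_0}$ with probability at least $3/4$. Extend it as a constant on $[1,t_{n+1}]$ and let $n\to\infty$. The laws are tight, and any limit is a weak solution starting from $(0,0)$ at time $1$ with the same property. The two signs give different laws. For $g=\zeta(y/\ell_{n_0})$ we get $v_*\le-1/2$ and $v^*\ge1/2$ at this starting point, so $CP(T,g)$ fails.
\end{proof}

\subsection{Isaacs equations}
We now let two players control $\gamma$, $b$ and a running cost, and consider
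\begin{equation}\label{hjbi}
-u_t-\sup_{\alpha}\inf_{\alpha'}\Big\{\gamma^{\alpha\alpha'}_{ij}V_iV_ju+b^{\alpha\alpha'}\cdot Du+f^{\alpha\alpha'}\Big\}=0\quad\text{on }(0,T)\times\R^d .
\end{equation}

\begin{Theorem}\label{isaacs}
Let $\sigma\in C_b^2$ and $1/2<\theta\le1$. Assume, uniformly in the controls, that $\gamma^{\alpha\alpha'}$ satisfies \eqref{ell} and is $\theta$-H\"older, that $b^{\alpha\alpha'}$ is bounded and Lipschitz, and that $f^{\alpha\alpha'}$ is bounded and $\theta$-H\"older. Let $u$ be a bounded upper semicontinuous subsolution and $v$ a bounded lower semicontinuous supersolution of \eqref{hjbi}, with $u(T,\cdot)\le v(T,\cdot)$. Then $u\le v$ on $(0,T]\times\R^d$.
\end{Theorem}

\begin{Remark}
By Theorem \ref{counter} with $k=1$, the statement is false for every $\theta<1/2$, even without controls.
\end{Remark}

\begin{proof}
Suppose that $u>v$ somewhere. Constants $C$ are independent of the parameters $\kappa,\varepsilon,\Lambda,\Lambda'$ introduced below.

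\smallskip\noindent{\bf Step 1.} \emph{Penalization.}
For small $\kappa>0$ let $\tilde u=u+\kappa(u^2-\|u\|^2)\le u$. Write $H$ for the sup-inf in \eqref{hjbi}. By the chain rule, in the viscosity sense,
\[
\tilde u_t+H[\tilde u]\ge\tfrac\lambda2\kappa|\sigma^TD\tilde u|^2-C\kappa .
\]
Fix $\vartheta\in(1/2,\theta)$. For $\varepsilon>0$ and $h\in\R^m$ set
\[
\nu=\varepsilon^\vartheta,\qquad w=\varepsilon^{-1}e^{\Lambda(T-t)},\qquad \xi=y-x-\sigma(t,x)h,
\]
\[
\phi(t,x,y,h)=\frac w2|\xi|^2+\frac{|h|^2}{2\nu}+\kappa\Big(\sqrt{1+|x|^2}+\Lambda'(T-t)+\frac1t\Big).
\]
For small $\kappa$, the function $\tilde u(t,x)-v(t,y)-\phi$ has a positive maximum, bounded below independently of $\varepsilon$. At a maximum point $w|\xi|^2+|h|^2/\nu\le C$, and $x$ lies in a compact set independent of $\varepsilon$. So $x-y\to0$ as $\varepsilon\to0$, and $t<T$ for small $\varepsilon$ by semicontinuity.

Let $q=\sigma(t,x)^TD_x\phi$. Stationarity in $h$ gives $h/\nu=w\sigma(t,x)^T\xi$, and hence $q=-h/\nu+O(w|\xi||h|)+O(\kappa)$. Since $\nu w|\xi|\to0$, for small $\varepsilon$ we have
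\begin{equation}\label{hq}
|h|\le C\nu(1+|q|).
\end{equation}

\smallskip\noindent{\bf Step 2.} \emph{The second order terms.}
Apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL} to $\tilde u$, to $-v$ and to the zero function of $h$. Fix a pair of controls. Let $\gamma,\gamma'$ be the values of $\gamma^{\alpha\alpha'}$ at $(t,x)$ and $(t,y)$, and put
\[
A=\gamma^{1/2},\qquad A'=A\,(A^{-1}\gamma'A^{-1})^{1/2}.
\]
Then $AA^T=\gamma$, $A'A'^T=\gamma'$, $|A'-A|\le C|x-y|^\theta$, and $(A'-A)A^T$ is symmetric. Let $a_l,a_l',e_l$ be the columns of $A,A',A'-A$. With $t$ fixed, let $c_l(s)$ be the curve through $(x,y,h)$ along which $x$, $y$ and $h$ move with velocities $\sigma(t,x)a_l$, $\sigma(t,y)a_l'$ and $e_l$. Test the matrix inequality of the theorem on sums on the vectors $\dot c_l(0)$. Up to an arbitrarily small error, the difference of the terms $\gamma_{ij}V_iV_j$ in the two viscosity inequalities is then at most
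\[
\sum_l\frac{d^2}{ds^2}\phi(t,c_l(s))\Big|_{s=0}
=\sum_l\Big(w|\dot\xi_l|^2+w\,\xi\cdot\ddot\xi_l+\frac{|e_l|^2}\nu\Big)+O(\kappa).
\]
Here $\dot\xi_l,\ddot\xi_l$ are the derivatives of $\xi$ along $c_l$. Write $\Gamma(a,a')=a_ia'_j\Gamma_{ij}(t,x)$. Direct differentiation gives $\dot\xi_l=O(|\xi|+|h|)$ and
\begin{align*}
\ddot\xi_l&=\Gamma(a_l',a_l')-\Gamma(a_l,a_l)-2\Gamma(a_l,e_l)+O(|\xi|+|h|)\\
&=\Gamma(e_l,a_l)-\Gamma(a_l,e_l)+\Gamma(e_l,e_l)+O(|\xi|+|h|).
\end{align*}
The first two terms in the last line cancel in the sum over $l$, because $(A'-A)A^T$ is symmetric. The third is $O(|x-y|)=O(|\xi|+|h|)$, because $2\theta\ge1$.

\smallskip\noindent{\bf Step 3.} \emph{Conclusion.}
The terms $b\cdot D$ contribute at most $Cw|\xi|(|\xi|+|h|)+C\kappa$. Also,
\[
\phi_t\le-\tfrac\Lambda2w|\xi|^2+Cw|\xi||h|-\Lambda'\kappa .
\]
Subtracting the two viscosity inequalities, we get
\[
\tfrac\lambda2\kappa|q|^2\le(C-\tfrac\Lambda2)w|\xi|^2+(C-\Lambda')\kappa+Cw|h|^2+\frac C\nu|x-y|^{2\theta}+C|x-y|^\theta .
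\]
Take $\Lambda=2C$ and $\Lambda'=C+1$, and then fix $\kappa$. The quantities $\nu^2/\varepsilon$, $\varepsilon^\theta/\nu$ and $\nu^{2\theta-1}$ tend to zero with $\varepsilon$. By \eqref{hq}, the last three terms are therefore $o(1)(1+|q|^2)$. This gives $\frac\lambda2\kappa|q|^2+\kappa\le o(1)(1+|q|^2)$, a contradiction.
\end{proof}

\section{Conclusions}
For linear equations, verification by comparison works exactly when the expected pay-off does not depend on the weak solution. For the operators \eqref{operator}, neither ellipticity nor brackets are needed for this. What matters is the balance between the smoothness $k$ of the fields and the H\"older exponent $\theta$ of $\gamma$, and the dividing line is $(k+1)\theta=1$.

Two questions are not settled here. We do not know what happens at $\theta=1/(k+1)$. Also, for equations with controlled volatility we have treated only $k=1$. The proof of Theorem \ref{main} uses the smoothness of solutions of a linear equation on a nilpotent group, and we do not know whether smoother fields lower the critical exponent for Bellman equations.

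\section{Appendix: Bounding derivatives by the oscillation along a path}
We prove Proposition \ref{key}. Fix an integer $N\ge2$ with
\begin{equation}\label{N}
\eta N\ge K+2 .
\end{equation}
Let $\mathfrak f$ be the free Lie algebra on $e_0,\dots,e_n$, graded by giving weight $2$ to $e_0$ and weight $1$ to the other generators. Let $\delta_s$ multiply elements of weight $w$ by $s^w$. Let $\mathfrak g$ be the quotient of $\mathfrak f$ by the elements of weight greater than $N$. We identify $\mathfrak g$ with the span of the elements of weight at most $N$, and with its nilpotent group through the exponential map. The left invariant fields that correspond to the generators are
\[
Y_i(\xi)=\frac{\operatorname{ad}_\xi}{1-e^{-\operatorname{ad}_\xi}}\,e_i,\qquad 0\le i\le n,
\]
and they satisfy H\"ormander's condition. Put $\mathcal L=Y_0+\sum_{i\ge1}Y_i^2$. Let $\B$ be the open unit ball of an inner product for which different weights are orthogonal, and let $\B_\rho=\delta_\rho\B$.

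We write $\|U\|_\theta$ for the H\"older norm on $\B$ with respect to a left invariant homogeneous distance. We write $\|U\|_{2+\theta}$ for the sum of these norms of $U$, $Y_0U$, $Y_iU$ and $Y_iY_jU$, $i,j\ge1$. The two norms are dominated by the Euclidean $C^\theta$ and $C^3$ norms, respectively, and their bounded sets are equicontinuous. We use two known facts.
\begin{itemize}
\item[(H)] A bounded distributional solution of $\mathcal LU=0$ in $\B$ is smooth \cite{Hormander}. By the closed graph theorem, $\|U\|_{C^l(\overline\B_{1/2})}\le C(l)\sup_\B|U|$ for every $l$.
\item[(S)] For smooth $U$, we have the interior Schauder estimate \cite[Theorem 2.1]{BZ}
\[
\|U\|_{2+\theta;\B_{1/4}}\le C\Big(\|\mathcal LU\|_{\theta;\B_{1/2}}+\sup_{\B_{1/2}}|U|\Big).
\]
\end{itemize}

The first lemma is a form of the lifting of \cite{RS} that needs no bracket condition. Let $\pi$ be the Lie homomorphism from $\mathfrak f$ to vector fields with $\pi e_i=V_i$. Write $e^V$ for the time-one flow of $V$, and set
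\[
\Phi_s(\xi)=e^{\pi\delta_s\xi}z,\qquad \xi\in\overline\B .
\]

\begin{Lemma}\label{lift}
Assume condition (1) of Proposition \ref{key}, and let $0<s\le r^{1+\eta}$. The derivatives of $\Phi_s$ of orders $1,2,3$ are bounded by $Cs$. For smooth $F$ and $i,j\ge1$, the functions
\begin{gather*}
Y_0(F\circ\Phi_s)-s^2(V_0F)\circ\Phi_s,\qquad Y_i(F\circ\Phi_s)-s(V_iF)\circ\Phi_s,\\
Y_iY_j(F\circ\Phi_s)-s^2(V_iV_jF)\circ\Phi_s
\end{gather*}
have $C^1(\overline\B)$ norms at most $Cr^{\eta N}\|\nabla F\|_{C^2}$.
\end{Lemma}

\begin{proof}
Use the coordinates $z/r$. There the fields $rV_i$ are bounded in every $C^l$. So if $\zeta\in\mathfrak f$ has weight $w$, the field $\pi\delta_s\zeta$ is $O((s/r)^w)$ in every $C^l$. This gives the bounds on $\Phi_s$.

Put $P=\pi\delta_s\xi$ and $P'=\pi\delta_sY_i(\xi)$. By variation of constants,
\[
d\Phi_s(Y_i)=\int_0^1(e^{\tau P}_*P')(\Phi_s(\xi))\,d\tau .
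\]
Since $\frac d{d\tau}e^{\tau P}_*P'=-e^{\tau P}_*[P,P']$, Taylor's formula in $\tau$ shows that this is the value at $\Phi_s(\xi)$ of
\[
\pi\delta_s\sum_{l=0}^N\frac{(-\operatorname{ad}_\xi)^l}{(l+1)!}Y_i(\xi),
\]
up to an error that is $O((s/r)^{N+1})$ together with its derivatives in $\xi$. The sum is computed in $\mathfrak f$. By the formula for $Y_i$, it equals $e_i$ modulo terms of weight greater than $N$. Back in the original coordinates, we have shown that
\[
d\Phi_s(Y_i)=(\pi\delta_se_i)\circ\Phi_s+R_i,\qquad \|R_i\|_{C^2}\le Cr^{\eta N}.
\]
The first two bounds follow from the chain rule. The third function equals
\[
sR_i\cdot\big(\nabla(V_jF)\circ\Phi_s\big)+Y_i\big(R_j\cdot(\nabla F\circ\Phi_s)\big),
\]
which obeys the same bound because $s\le r$.
\end{proof}

The second lemma replaces a Harnack inequality. It says that a function which nearly solves $\mathcal LU=0$, and is small along one path, is small in a full neighborhood of the starting point.

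\begin{Lemma}\label{model}
There are $\varrho\in(0,1/4)$ and $C$, depending only on $n,N,\lambda,\theta$, with the following property. Let $\Xi$ start at $0$ and move along $Y_0,\dots,Y_n$ with bounds $(\lambda,1)$. Let $\tau$ be the minimum of $1$ and its exit time from $\B_{1/2}$. Then every $U\in C^\infty(\overline\B)$ satisfies
\[
\|U\circ\delta_\varrho\|_{2+\theta}\le\varrho^{N+1}\|U\|_{2+\theta}+C\Big(\|\mathcal LU\|_\theta+\E\sup_{t\le\tau}|U(\Xi_t)|\Big).
\]
\end{Lemma}

\begin{proof}
{\bf Step 1.} \emph{Compactness.}
Suppose that $\mathcal LU=0$, $|U|\le1$, and $U$ vanishes to infinite order at $0$. By (H) and Taylor's formula, $\|U\circ\delta_\rho\|_{2+\theta}\le C'\rho^{N+2}$ for $\rho\le1/4$, where $C'$ does not depend on $U$. Fix $\varrho<1/4$ with $C'\varrho<1$.

If no constant $C$ works for this $\varrho$, there are functions $U_l$ and processes $\Xi^l$ with
\[
\|U_l\|_{2+\theta}=1,\qquad \|U_l\circ\delta_\varrho\|_{2+\theta}\ge\varrho^{N+1},\qquad
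\|\mathcal LU_l\|_\theta+\E\sup_{t\le\tau_l}|U_l(\Xi^l_t)|\to0 .
\]
Along a subsequence, $U_l$ converges uniformly to a function $U$ with $|U|\le1$ and $\mathcal LU=0$. By (H), $U$ is smooth. By (S) applied to $U_l-U$, we have $\|U\circ\delta_\varrho\|_{2+\theta}\ge\varrho^{N+1}$. We reach a contradiction once we show that $U$ vanishes to infinite order at $0$.

\smallskip\noindent{\bf Step 2.} \emph{Vanishing to infinite order.}
Let $\mathcal I$ be the set of $F\in C^\infty(\B)$ such that $\sup_{t\le\tau_l}|F(\Xi^l_t)|\to0$ in probability. Then $U\in\mathcal I$, and every element of $\mathcal I$ vanishes at $0$.

The stopped processes have uniformly bounded coefficients. So they are equicontinuous in probability, and the $\tau_l$ are bounded away from zero in probability. It follows that a smooth $G$ belongs to $\mathcal I$ as soon as one of
\[
\int_0^{\tau_l}G(\Xi^l_t)^2\,dt,\qquad \sup_{t\le\tau_l}\Big|\int_0^tG(\Xi^l_{t'})\,dt'\Big|
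\]
tends to zero in probability.

Let $F\in\mathcal I$. It\^o's formula for $F^2$ gives
\[
\E\int_0^{\tau_l}\sum_{i\ge1}(Y_iF)(\Xi_t^l)^2\,dt\le C_F\,\E\sup_{t\le\tau_l}|F(\Xi_t^l)|\to0 .
\]
Hence $Y_iF\in\mathcal I$, and then $Y_iY_jF\in\mathcal I$, for $i,j\ge1$. In It\^o's formula for $F$, every term other than the integral of $Y_0F$ now tends to zero uniformly in probability. So $Y_0F\in\mathcal I$ as well.

Consequently every word in $Y_0,\dots,Y_n$, applied to $U$, vanishes at $0$. These words span all left invariant differential operators, so all derivatives of $U$ vanish at $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Replacing $V_i$ by $(a(z)^{1/2})_{ij}V_j$ for $i\ge1$, we may assume that $a(z)=I$. This changes the constants in the hypotheses and in the conclusion only by controlled factors. Put
\[
\mathcal E=\E\sup_{0\le t\le r^2}|u(Z_t)-u(z)|,\qquad U_s=u\circ\Phi_s-u(z),\qquad 0<s\le r^{1+\eta}.
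\]
Note that $U_{\varrho s}=U_s\circ\delta_\varrho$.

\smallskip\noindent{\bf Step 1.} \emph{Lifting the equation.}
By Lemma \ref{lift} and the equation for $u$,
\[
\mathcal LU_s=s^2f\circ\Phi_s+(I-a\circ\Phi_s)_{ij}Y_iY_jU_s-s(\beta_i\circ\Phi_s)Y_iU_s+E_s ,
\]
where $\|E_s\|_\theta\le Cr^{\eta N-K}\le Cr^2$ by \eqref{N}. Since $\Phi_s$ is $Cs$-Lipschitz, we have $\|I-a\circ\Phi_s\|_\theta\le Cs^\theta$ and $\|s\beta\circ\Phi_s\|_\theta\le Cs/r$. Therefore
\begin{equation}\label{lifteq}
\|\mathcal LU_s\|_\theta\le Cr^2+C(r^\theta+r^\eta)\|U_s\|_{2+\theta}.
\end{equation}

\smallskip\noindent{\bf Step 2.} \emph{Lifting the path.}
The process $Z_{s^2t}$ moves along $s^2V_0,sV_1,\dots,sV_n$, with coefficients $A_{s^2t}$ and $s\beta_{s^2t}$ and the rescaled Brownian motion. For small $r$ we have $|s\beta_{s^2t}|\le1$. Let $\Xi$ start at $0$ and move along $Y_0,\dots,Y_n$ with the same coefficients and the same Brownian motion, and define $\tau$ as in Lemma \ref{model}.

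Apply Lemma \ref{lift} to the coordinate functions. It shows that, up to time $\tau$, the process $\Phi_s(\Xi_t)$ solves the It\^o equation of $Z_{s^2t}$ with errors $O(r^{\eta N})$ in the drift and the volatility. The coefficients of that equation have bounded Lipschitz constants, because $s\le r$. By Gronwall's lemma,
\[
\E\sup_{t\le\tau}|\Phi_s(\Xi_t)-Z_{s^2t}|\le Cr^{\eta N}.
\]
Since $\|\nabla u\|\le Cr^{-K}$, we conclude that
\begin{equation}\label{liftpath}
\E\sup_{t\le\tau}|U_s(\Xi_t)|\le\mathcal E+Cr^2 .
\end{equation}

\smallskip\noindent{\bf Step 3.} \emph{Iteration.}
For small $r$, Lemma \ref{model} together with \eqref{lifteq} and \eqref{liftpath} gives
\[
\|U_{\varrho s}\|_{2+\theta}\le\varrho^N\|U_s\|_{2+\theta}+C(\mathcal E+r^2).
\]
Start from $s_0=r^{1+\eta}$, where $\|U_{s_0}\|_{2+\theta}\le Cr^{-K}$. Iterate until the first $l$ with $\varrho^l\le r^\eta$, and let $s=\varrho^ls_0$. Then $\varrho r^{1+2\eta}\le s\le r$ and
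\[
\|U_s\|_{2+\theta}\le Cr^{\eta N-K}+C(\mathcal E+r^2)\le C(\mathcal E+r^2).
\]
Evaluating at $\xi=0$ and using Lemma \ref{lift} once more,
\[
s^2|V_iV_ju(z)|+s|V_iu(z)|\le C(\mathcal E+r^2),\qquad i,j\ge1 .
\]
Dividing by $s^2$ gives \eqref{keybound}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} E. Bayraktar and M. S\^{\i}rbu, \emph{Stochastic Perron's method and verification without smoothness using viscosity comparison: the linear case}, Proc. Amer. Math. Soc. \textbf{140} (2012), 3645--3654.

\bibitem{BS2} E. Bayraktar and M. S\^{\i}rbu, \emph{Stochastic Perron's method for Hamilton--Jacobi--Bellman equations}, SIAM J. Control Optim. \textbf{51} (2013), 4274--4294.

\bibitem{BBLU} M. Bramanti, L. Brandolini, E. Lanconelli and F. Uguzzoni, \emph{Non-divergence equations structured on H\"ormander vector fields: heat kernels and Harnack inequalities}, Mem. Amer. Math. Soc. \textbf{204} (2010), no. 961.

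\bibitem{BZ} M. Bramanti and M. Zhu, \emph{$L^p$ and Schauder estimates for nonvariational operators structured on H\"ormander vector fields with drift}, Anal. PDE \textbf{6} (2013), 1793--1855.

\bibitem{CM} P.-\'E. Chaudru de Raynal and S. Menozzi, \emph{Regularization effects of a noise propagating through a chain of differential equations: an almost sharp result}, Trans. Amer. Math. Soc. \textbf{375} (2022), 1--45.

\bibitem{CK} C. Costantini and T. G. Kurtz, \emph{Viscosity methods giving uniqueness for martingale problems}, Electron. J. Probab. \textbf{20} (2015), no. 67.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{CPP} D. Criens, H. Park and J. Park, \emph{Stochastic control representations for extremal solutions of HJB Dirichlet problems with measurable coefficients}, arXiv:2611.21092.

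\bibitem{FV} W. H. Fleming and D. Vermes, \emph{Convex duality approach to the optimal control of diffusions}, SIAM J. Control Optim. \textbf{27} (1989), 1136--1155.

\bibitem{Hormander} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{Ishii} H. Ishii, \emph{On uniqueness and existence of viscosity solutions of fully nonlinear second-order elliptic PDEs}, Comm. Pure Appl. Math. \textbf{42} (1989), 15--45.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{Krylov00} N. V. Krylov, \emph{On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients}, Probab. Theory Related Fields \textbf{117} (2000), 1--16.

\bibitem{Krylov14} N. V. Krylov, \emph{To the theory of viscosity solutions for uniformly elliptic Isaacs equations}, J. Funct. Anal. \textbf{267} (2014), 4321--4340.

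\bibitem{KS} A. Kulik and M. Scheutzow, \emph{Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach}, Ann. Probab. \textbf{48} (2020), 3041--3076.

\bibitem{Menozzi} S. Menozzi, \emph{Martingale problems for some degenerate Kolmogorov equations}, Stochastic Process. Appl. \textbf{128} (2018), 756--802.

\bibitem{Pham} H. Pham, \emph{Continuous-time stochastic control and optimization with financial applications}, Springer, Berlin, 2009.

\bibitem{Priola} E. Priola, \emph{On weak uniqueness for some degenerate SDEs by global $L^p$ estimates}, Potential Anal. \textbf{42} (2015), 247--281.

\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976), 247--320.

\bibitem{Sirbu} M. S\^{\i}rbu, \emph{Stochastic Perron's method and elementary strategies for zero-sum differential games}, SIAM J. Control Optim. \textbf{52} (2014), 1693--1711.

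\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional diffusion processes}, Springer, Berlin, 1979.

\end{thebibliography}
\end{document}
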